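\documentclass[prd,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Ker}{\mathcal{N}}
\newcommand{\Ord}{\mathcal{O}}
\newcommand{\RR}{\mathbb{R}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Existence and multiplicity of time-periodic solutions of vacuum Einstein equations near Anti-de Sitter space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the vacuum Einstein equations with a negative cosmological constant have smooth, horizonless, asymptotically Anti-de Sitter (AdS), time-periodic solutions in every spacetime dimension $d+1\geq 5$. For $d\geq5$ they bifurcate from all eigenfrequencies of AdS except the two lowest, and for $d=4$ from all even ones starting at $6$. An eigenfrequency of multiplicity $k$ in our symmetry class gives at least $k$ one-parameter families, each represented by a convergent series. In $3+1$ dimensions we prove, with no symmetry assumption, that $(+++)$ resonances are absent. We deduce that the same lower bound holds there for every eigenfrequency, through the fourth order of perturbation theory.
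\end{abstract}

\maketitle

\section{Introduction.}

Small perturbations of Anti-de Sitter (AdS) space are expected to be generically turbulent \cite{br}, with exceptions organized around time-periodic (TP) solutions \cite{mr}. In vacuum such solutions are called geons. They were first studied perturbatively in \cite{dhs} and numerically in \cite{hs}. Rostworowski \cite{R} developed higher order perturbation theory of $AdS_4$ in axial symmetry and examined the eigenfrequencies $\omega\leq 8$ at third order. His results suggested three conjectures: 1) regular, asymptotically AdS, vacuum TP solutions exist and bifurcate from the linear eigenfrequencies; 2) the number of families bifurcating from an eigenfrequency is its multiplicity; 3) there are no $(+++)$ resonances, that is, three modes never drive a mode whose frequency is the sum of theirs.

More evidence has accumulated since. In $3+1$ dimensions, three helical families with $\omega=5$ were constructed numerically \cite{mfgf}, further seeds were examined in \cite{ds}, and the families with $\omega=3$ were classified at fifth order \cite{ff}. In $4+1$ dimensions, Ishii and Murata \cite{im} reduced the problem to ordinary differential equations and solved them numerically and to fourth order. All these results are case by case.

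Existence theorems are known for related models: semilinear equations on a fixed background \cite{cs1}, and boson stars, whose metric is stationary, at simple eigenvalues \cite{cdk}. For a real self-gravitating scalar field, rigorous work has so far addressed the interaction coefficients \cite{cs2}. A construction of vacuum solutions by analytic continuation was proposed in \cite{ch}, but as far as we know that argument has remained incomplete. We know of no existence proof for a vacuum geon in any dimension.

Our main result, Theorem~1, is such a proof in all dimensions $d+1\geq5$. It covers degenerate eigenfrequencies and gives at least as many families of exact solutions as the multiplicity. The symmetry behind it is not available in $3+1$ dimensions. There Theorem~2 proves conjecture 3), and the lower bound in conjecture 2) for all eigenfrequencies through fourth order. We prove neither a matching upper bound for degenerate eigenfrequencies nor exact existence in $3+1$ dimensions.

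Several ideas are borrowed. For $d=4$ our symmetry class is that of \cite{im}. Treating stationary Lorentzian metrics with the Riemannian isomorphism theorems of \cite{gl,lee} follows \cite{acd,cdk}. Counting bifurcating solutions by Lusternik--Schnirelmann theory goes back to \cite{bohme,weinstein}. A group-theoretical origin of selection rules was suggested in \cite{yang} and established for a test scalar field in \cite{en}.

Section~II fixes the notation. Exact solutions are constructed in Sec.~III, and $AdS_4$ is treated in Sec.~IV. In Sec.~V we count families in specific sectors and compare with \cite{R}. Section~VI lists what remains open.

\section{Vacuum perturbations of $AdS_{d+1}$ - notation and strategy}

We set the AdS radius to one, so $\Lambda=-d(d-1)/2$. On $\RR_t\times\RR^d_x$, with $r=|x|$ and $A=1+r^2$, the AdS metric is
\begin{equation}
\bar g=-A\,dt^2+\frac{dr^2}{A}+r^2d\Omega^2
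=\frac{dz^2-(1+z^2/4)^2dt^2+(1-z^2/4)^2d\Omega^2}{z^2},
\qquad r=\frac1z-\frac z4 .
\end{equation}
Its volume element is $dt\,d^dx$. The boundary $z=0$ carries the metric $\gamma=-dt^2+d\Omega^2$. We write $\vartheta=z\partial_z$. Contractions and covariant derivatives refer to $\bar g$. The size $|h|$ of a tensor is measured with the hyperbolic metric $g_+=\bar g+2A\,dt^2$.

For $g=\bar g+h$ put
\begin{equation}
\label{E}
\E^{\mu\nu}(h)=2\sqrt{\det g/\det\bar g}\;(G^{\mu\nu}+\Lambda g^{\mu\nu}),\qquad
\E(h)=Lh+E_2(h,h)+E_3(h,h,h)+\dots ,
\end{equation}
with $E_n$ symmetric and multilinear. With $\widehat h=h-\frac12\bar g\tr h$, the linear part is
\begin{equation}
\label{L}
Lh=\widehat{Ph}+\widehat{\Lie_C\bar g},\qquad C=\dv\widehat h,\qquad Ph=-\Box h-2h+2\bar g\tr h .
\end{equation}
Here $P$ is the Lichnerowicz Laplacian plus $2d$.

We use three properties of $\E$. It commutes with the isometries of $\bar g$. It satisfies the Bianchi identity
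\begin{equation}
\label{bianchi}
\nabla_\mu\E^{\mu\nu}+\delta\Gamma^\nu_{\alpha\beta}\,\E^{\alpha\beta}=0,
\end{equation}
where $\delta\Gamma$ is the difference of the connections of $g$ and $\bar g$. Finally, it is the variational derivative of $-2\int\sqrt{-g}\,(R-2\Lambda)$, so its linearization $\E'(h)$ obeys
\begin{equation}
\label{green}
h'\cdot\E'(h)h''-h''\cdot\E'(h)h'=\dv J .
\end{equation}
The current $J$ is covariant and bilinear in $h',h''$ and their first derivatives. Its flux through infinity vanishes if these are $\Ord(z^\delta)$ with $2\delta>d$.

A construction of TP solutions has to deal with three problems:
\begin{enumerate}
\item the nonlinearity generates all harmonics of the basic frequency, and these resonate with the spectrum;
\item the gauge must be fixed, or factored out, without losing the variational structure;
\item for a degenerate eigenfrequency, the equations for the mixing parameters must have real roots.
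\end{enumerate}
In Sec.~III a symmetry eliminates the higher harmonics altogether. In Sec.~IV selection rules make them harmless through fourth order. In both cases the last problem is solved by the Lusternik--Schnirelmann theorem: a smooth function on $\RR P^{k-1}$ has at least $k$ critical points.

\section{Exact solutions for $d\geq4$}

\subsection{The symmetry class.}

Write $x=(w,y)\in\mathbb C^2\times\RR^{d-4}$ and $\varrho=|w|$. Let $U_s$ be the rotation $w\mapsto e^{is}w$, with generator $R$. Fix a closed subgroup $H\subset O(d-4)$ acting on $y$. Let $G$ be the group generated by $H$, by $U_{\pi/2}$, and by $SU(2)$ acting on $w$. We look for metrics invariant under $G$, under the reflection $\Theta:(t,w,y)\mapsto(-t,\bar w,y)$, and under the flow of
\begin{equation}
K=\partial_t+\frac{\omega}{4}R .
\end{equation}

For $w\neq0$ an $SU(2)$-invariant coframe consists of $dt$, $dy^a$, $d\varrho$, $\mathrm{Im}(\bar w\cdot dw)$, and
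\begin{equation}
\sigma=w_1dw_2-w_2dw_1
\end{equation}
together with $\bar\sigma$. We have $U_s^*\sigma=e^{2is}\sigma$, while the real forms listed are invariant under $U_s$. In this coframe the components of an $SU(2)$-invariant tensor depend only on $(t,\varrho,y)$. Invariance under $U_{\pi/2}$ removes all terms linear in $\sigma,\bar\sigma$. Hence invariant functions and vectors are $R$-invariant, and therefore independent of $t$. An invariant symmetric tensor has the form
\begin{equation}
\label{ansatz}
h=h_0+\mathrm{Re}\left(e^{-i\omega t}\varphi(\varrho,y)\,\sigma^2\right),
\end{equation}
where $h_0$ is $R$-invariant and independent of $t$, and $\varphi$ is real. The tensor $\E(h)$ is again invariant, so no higher harmonics appear.

On tensors (\ref{ansatz}),
\begin{equation}
\label{D}
\partial_th=\omega Dh,\qquad D=\tfrac12\left(U_{-\pi/8}^*-U_{\pi/8}^*\right).
\end{equation}
Thus the time derivative is a \emph{bounded} operator. It suffices to solve the equations at $t=0$ with $\partial_t$ replaced by $\omega D$. After gauge fixing they are elliptic in $x$, although $K$ is spacelike in part of the spacetime.

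\subsection{The linear problem.}

The manifold $(S^1_t\times\RR^d,g_+)$ is hyperbolic and conformally compact. Let $C^{n,\alpha}$, $0<\alpha<1$, be its H\"older spaces, and let $C^{n,\alpha}_\delta=A^{-\delta/2}C^{n,\alpha}$. Consider the Riemannian operators $P$ on symmetric tensors and $\nabla^*\nabla+d$ on one-forms. By Theorem~C and Propositions~D and~E of \cite{lee}, for $0<\delta<d$ they are Fredholm of index zero from $C^{n+2,\alpha}_\delta$ to $C^{n,\alpha}_\delta$, and their kernels are the $L^2$ kernels.

These kernels are trivial. On one-forms and on pure traces the operators are manifestly positive. On trace-free tensors $P=\nabla^*\nabla-2$, and on a hyperbolic manifold we have Koiso's identity
\[
\int|\nabla h|^2=\int\Big(\tfrac12|\nabla_\alpha h_{\beta\mu}-\nabla_\beta h_{\alpha\mu}|^2+|\dv h|^2+(d+1)|h|^2\Big).
\]
So both operators are isomorphisms, also when restricted to $t$-independent tensors. On such tensors the substitution $dt\to i\,dt$ intertwines the connections of $g_+$ and $\bar g$. Therefore
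\begin{equation}
\label{iso}
P\ \text{ and }\ \Box-d\ \text{ are isomorphisms }\ C^{n+2,\alpha}_\delta\to C^{n,\alpha}_\delta\ \text{ on $t$-independent tensors on AdS.}
\end{equation}

Fix $\delta=d-\frac12$. We identify a tensor (\ref{ansatz}) with the $t$-independent tensor that has the same components at $t=0$. Let $\mathcal X$ be the Banach space of $G$- and $\Theta$-invariant such tensors which lie in $C^{3,\alpha}_\delta$ together with their first and second Lie derivatives along the generators of $SO(d)$. Define $\mathcal Y$ in the same way with $C^{1,\alpha}_\delta$. The angular derivatives will be needed only for the asymptotics.

Let $P_\omega:\mathcal X\to\mathcal Y$ be $P$ with $\partial_t$ replaced by $\omega D$. The operator $P_0$ commutes with rotations and with $\Theta$, so it is an isomorphism by (\ref{iso}). The difference $P_\omega-P_0$ contains no spatial derivatives and has coefficients $\Ord(z)$, so it is compact. Hence $P_\omega$ is Fredholm of index zero.

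We now find its kernel. The two terms in (\ref{ansatz}) decouple, and $P_\omega h_0=P_0h_0=0$ forces $h_0=0$. For the second term, note that the $w_i$ are embedding coordinates of AdS, so $\nabla\nabla w_i=w_i\bar g$ and $\nabla w_i\cdot\nabla w_j=w_iw_j$. For $\psi=\psi(t,\varrho,y)$ we also have $\nabla\psi\cdot\nabla w_i=w_i(\varrho^{-1}\partial_\varrho+r\partial_r)\psi$. It follows that $\nabla\sigma=dw_1\otimes dw_2-dw_2\otimes dw_1$ and
\begin{gather*}
\sigma\cdot\sigma=0,\qquad \sigma\cdot\nabla\psi=0,\qquad \sigma^\alpha\nabla_\alpha\sigma_\mu=0,\qquad \Box\sigma_\mu=d\cdot\sigma_\mu,\\
\nabla^\alpha\sigma_\mu\nabla_\alpha\sigma_\nu=\sigma_\mu\sigma_\nu,\qquad
\nabla^\alpha\psi\,\nabla_\alpha\sigma_\mu=\sigma_\mu(\varrho^{-1}\partial_\varrho+r\partial_r)\psi .
\end{gather*}
So $\psi\sigma^2$ is transverse and traceless. On scalars $\Box=-A^{-1}\partial_t^2+\Delta_{\RR^d}+(r\partial_r)^2+d\,r\partial_r$, and we obtain
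\begin{equation}
\label{master}
P(\psi\sigma^2)=-\sigma^2\Big[-\frac{\partial_t^2}{A}+\partial_\varrho^2+\frac7\varrho\partial_\varrho+\Delta_y+(r\partial_r)^2+(d+4)r\partial_r+2(d+2)\Big]\psi .
\end{equation}
The bracket is a Klein--Gordon operator on $AdS_{d+5}$, acting on $O(8)$-invariant functions, with $\varrho$ the radius in $\RR^8$. Its two fall-off rates are $r^{-2}$ and $r^{-d-2}$.

An element of the kernel is smooth by elliptic regularity. Its $dw_2^2$ component is $\varphi w_1^2/2$. Thus $\varphi\varrho^2$ is smooth, even in $\varrho$, and zero at $\varrho=0$, so $\varphi$ is smooth on $\RR^8\times\RR^{d-4}$. Moreover $|\varphi|\lesssim\varrho^{-2}r^{-\delta}$, and $\varrho^{-2}$ is integrable on $S^{d+3}$. Each spherical harmonic coefficient of $\varphi$ is therefore $\Ord(r^{-\delta-2})$, which excludes the slow fall-off. So $\varphi$ is a combination of the usual Klein--Gordon normal modes
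\begin{equation}
\label{modes}
\varphi_{\ell,j}=\frac{r^\ell\,Y_\ell}{A^{(d+2+\ell)/2}}\;P_j^{(\ell+d/2+1,\;d/2)}\Big(\frac{1-r^2}{1+r^2}\Big),\qquad \omega=d+2+\ell+2j .
\end{equation}
Here $P_j^{(a,b)}$ are Jacobi polynomials and $Y_\ell$ is an $O(8)\times H$-invariant harmonic of degree $\ell$ on $S^{d+3}$. Conversely, all these modes belong to $\mathcal X$.

Fix $\omega_0=d+2+N$ with an integer $N\geq0$, and let $\Ker=\ker P_{\omega_0}$. Summing over $\ell=N,N-2,\dots$ gives the multiplicity
\begin{equation}
\label{mult}
k=\dim\Ker=\dim\{\text{$H$-invariant polynomials in $\varrho^2$ and $y$, homogeneous of degree $N$ in $(\varrho,y)$}\}.
\end{equation}

\subsection{The gauge.}

We shall solve
\begin{equation}
\label{F}
F(h,\omega):=\E(h)-\widehat{\Lie_C\bar g}=0,\qquad C=\dv\widehat h,
\end{equation}
with $\partial_t=\omega D$. For small $h$ the map $F:\mathcal X\times\RR\to\mathcal Y$ is real-analytic, since it is built from bounded linear maps, products and convergent power series. By (\ref{L}) its linear part is $\widehat{P_\omega h}$.

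A small solution of (\ref{F}) solves the Einstein equations. Indeed, inserting $\E=\widehat{\Lie_C\bar g}$ into (\ref{bianchi}) gives
\[
(\Box-d)C^\nu+\delta\Gamma^\nu_{\alpha\beta}\,(\widehat{\Lie_C\bar g})^{\alpha\beta}=0 .
\]
The vector $C\in C^{2,\alpha}_\delta$ is invariant, hence independent of $t$. The operator acting on it is a small perturbation of the isomorphism (\ref{iso}), so $C=0$. The solution is also smooth: (\ref{F}) is a quasilinear elliptic system in $x$ and $D$ preserves H\"older regularity, so the Schauder bootstrap applies.

This gauge fixing keeps the variational structure. Let $\langle h,h'\rangle=\int_{t=0}h\cdot h'\,d^dx$, which converges on $\mathcal Y$ because $2\delta>d$. For invariant tensors the current in (\ref{green}) is independent of $t$, so its divergence integrates to zero over the slice. For the same reason
\[
-\langle h',\widehat{\Lie_{C}\bar g}\rangle=2\int\dv\widehat{h'}\cdot\dv\widehat h\;d^dx .
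\]
Thus $\partial_hF$ is symmetric, and $F$ is the gradient of $\mathcal S(h,\omega)=\int_0^1\langle h,F(sh,\omega)\rangle\,ds$.

\subsection{The bifurcation equation.}

Assume $k\geq1$. The pairing is indefinite, but it is positive on $\Ker$, because $u\cdot u=2\varphi^2\varrho^4$ for $u=\mathrm{Re}(\varphi\sigma^2)$. Hence $\mathcal X$ and $\mathcal Y$ both split as $\Ker\oplus\Ker^\perp$. The operator $\partial_hF(0,\omega_0)$ is symmetric and has index zero, so it is an isomorphism between the two complements.

By the analytic implicit function theorem, for small $u\in\Ker$ and small $\nu=\omega-\omega_0$ there is a unique small $v(u,\omega)\in\Ker^\perp$ with $F(u+v,\omega)\in\Ker$. It satisfies $v=\Ord(|u|^2+|\nu||u|)$. Put $f(u,\omega)=\mathcal S(u+v,\omega)$. Then $\partial_uf[u']=\langle u',F(u+v,\omega)\rangle$, so (\ref{F}) is equivalent to $\partial_uf=0$.

The symmetry $U_{\pi/4}^*$ acts as $-1$ on $\Ker$, so $f$ is even in $u$. By (\ref{master}), $P_\omega u=-(\omega^2-\omega_0^2)u/A$. Therefore
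\begin{equation}
\label{f}
f=-\nu\,Q(u)+W(u)+\Ord\left(\nu^2|u|^2+|\nu||u|^4+|u|^6\right),\qquad Q(u)=\omega_0\langle u,u/A\rangle,
\end{equation}
where $Q$ is positive definite and $W$ is a quartic form. We do not need to know $W$.

Substitute $u=\epsilon\lambda e$, with $Q(e)=1$, and $\nu=\epsilon^2\mu$. The function
\begin{equation}
\tilde f=\epsilon^{-4}(f+\epsilon^2\nu)=\mu(1-\lambda^2)+\lambda^4W(e)+\Ord(\epsilon^2)
\end{equation}
is analytic in $(\epsilon^2,\lambda,\mu,e)$. At $\epsilon=0$ it is stationary in $(\lambda,\mu)$ at the point $(1,2W(e))$, with Hessian determinant $-4$. This stationary point continues analytically to small $\epsilon$, uniformly in $e$. Let $W_\epsilon(e)=W(e)+\Ord(\epsilon^2)$ be the stationary value.

The function $W_\epsilon$ is even, so it is defined on $\{Q=1\}/\pm\,=\RR P^{k-1}$ and has at least $k$ critical points there. At each of them the derivatives of $\tilde f$ in both $\lambda$ and $e$ vanish, which means $\partial_uf=0$. For every small $\epsilon>0$ we thus have $k$ solutions
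\begin{equation}
\label{sol}
h=\epsilon\,e+\Ord(\epsilon^2),\qquad \omega=\omega_0+2W(e)\,\epsilon^2+\Ord(\epsilon^4).
\end{equation}
A time translation multiplies $\varphi$ in (\ref{ansatz}) by a phase, which must be $\pm1$ if $\varphi$ is to remain real. So no two of these solutions are related by a time translation.

The solutions can be arranged in families. The set of critical pairs $(\epsilon,e)$ is defined by analytic equations on a compact set. By definable choice one can select $k$ critical points, distinct up to sign, as subanalytic functions of $\epsilon$. A bounded subanalytic function of one variable has a convergent expansion in $\epsilon^{1/p}$ for some integer $p\geq1$ (see \cite{vdd} for both facts). If $k=1$, or if the limit of $e(\epsilon)$ is a nondegenerate critical point of $W$ on $\{Q=1\}$, the implicit function theorem gives $p=1$.

Conversely, let $\partial_uf=0$ with $u\neq0$ and with $u,\nu$ small. Contracting with $u$ gives $\nu=2W(u)/Q(u)+\Ord(|u|^4)$. The choice $\epsilon^2=-\partial_\omega f$ then yields a stationary point of $\tilde f$ near $(1,2W(e))$. So every small nonzero solution of (\ref{F}) with $\omega$ near $\omega_0$ arises in this way.

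\subsection{The behavior at infinity.}

In an orthonormal frame near the boundary,
\[
P_0=-\vartheta(\vartheta-d)+M+\Ord(z).
\]
The remainder involves $h$, $\vartheta h$ and at most two angular derivatives. The constant $M$ equals $0$ on the trace-free tangential components, $d+1$ on the mixed components, and $2d$ on the remaining two \cite{gl}. The only indicial root in $[\delta,\delta+1]$ is therefore $d$, and it occurs only for $M=0$.

For a solution of (\ref{F}), the remainder, the term $(P_\omega-P_0)h$ and the nonlinear terms are all $\Ord(z^{\delta+1})$. Integrating the resulting ordinary differential equation in $z$ gives
\begin{equation}
\label{asym}
h=z^d\,T+\Ord(z^{d+1/2}),
\end{equation}
with $T$ tangential and trace-free. So the conformal boundary metric is $\gamma$, and $T$ is, up to normalization, the boundary stress tensor relative to AdS.

The same argument applied to $h-\epsilon e$ gives $T=\epsilon\,T[e]+\Ord(\epsilon^2)$, where $T[e]$ is the coefficient for the linear mode. We have $T[e]\neq0$, because $P_j^{(a,b)}(-1)\neq0$ and the harmonics in (\ref{modes}) are linearly independent. Hence $T$ depends on $t$.

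No change of conformal frame makes $T$ stationary. Suppose that a future-directed, everywhere timelike conformal Killing field of $\gamma$ preserves $T$. Such fields form a convex cone in $so(d,2)$. The cone is invariant under $SU(2)$, under the flow of $K$, and under $-\Theta_*$, and these maps generate a group with compact closure. Averaging over $SU(2)$ gives an element of $su(2)\oplus so(d-4,2)$. Averaging along $K$ then gives an element of $\RR R\oplus\RR\partial_t\oplus so(d-4)$, and $-\Theta_*$ removes the last summand. We get a timelike field $a\partial_t+bR$, so $|b|<a$. Since $\omega/4>1$, it is independent of $K$. Then $\partial_t$ preserves $T$, a contradiction.

Finally, $|h|$ is uniformly small. So $t$ is a time function, and every point can exchange causal signals with the boundary. We have proved the following.

\medskip
\noindent\textbf{Theorem 1.} \textit{Let $d\geq4$, let $H\subset O(d-4)$ be closed, and let $\omega_0=d+2+N$ have multiplicity $k\geq1$, given by (\ref{mult}). Then at least $k$ one-parameter families of smooth, horizonless solutions $g=\bar g+h$ of the vacuum Einstein equations on $\RR\times\RR^d$ bifurcate from AdS at the frequency $\omega_0$. They have the form (\ref{ansatz}), (\ref{sol}), with minimal period $2\pi/\omega$, and at given $\epsilon$ no two are related by a time translation. They are asymptotically AdS in the sense of (\ref{asym}), and no timelike conformal Killing field of the boundary preserves $T$. Each family is a series in $\epsilon^{1/p}$, for some integer $p$, that converges in $\mathcal X$. If $k=1$ then $p=1$, and the family is locally unique among solutions of (\ref{F}) up to time translation.}

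\section{Perturbations of $AdS_4$ without symmetry}

For $d=3$ there is no rotation that preserves the orbits of a symmetry group while acting nontrivially on the invariant metrics, so we return to perturbation theory. In this section all tensors are $2\pi$-periodic in $t$, and $\langle h,h'\rangle=\int_0^{2\pi}dt\int d^3x\;h\cdot h'$.

A \emph{sector} is a choice of integer frequency $\omega$, angular numbers $\ell,m$, and type (polar or axial). Let $X_p$ consist of the smooth symmetric tensors $h$ which involve finitely many sectors, are real-analytic near $r=0$, and for which $z^{2-p}h$ is smooth up to $z=0$. Then $|h|=\Ord(z^p)$, and $X_3$ is the class of regular, asymptotically AdS perturbations.

The operator $L$ and the Killing fields of AdS preserve $X_p$, and $E_n$ maps $X_3^n$ to $X_{3n}$. By (\ref{green}), the forms $\langle h',Lh\rangle$ and $\langle h',E_n(h_1,\dots,h_n)\rangle$ are totally symmetric on $X_3$. We now write $\Ker$ for the kernel of $L$ in $X_3$.

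We take the following facts from linear theory \cite{iw,dhs,R}. Solutions of $Lh=0$ that are regular at the center are pure gauge if $\ell\leq1$. In each sector with $\ell\geq2$ they form, modulo gauge, a one-dimensional space with a representative analytic near $r=0$. It is described by a gauge invariant master variable obeying a radial equation, so a solution which is pure gauge near the boundary is pure gauge everywhere. This solution can be brought to $X_3$ by a gauge transformation exactly when
\begin{equation}
\label{spectrum}
|\omega|=1+\ell+2j\ \ \text{(polar)},\qquad |\omega|=2+\ell+2j\ \ \text{(axial)},\qquad j=0,1,\dots
\end{equation}

\subsection{The inhomogeneous linear equation.}

Near the boundary we use the Fefferman--Graham (FG) gauge $h=z^{-2}q$, with $q$ tangential. It is reached by integration in $z$. For $h\in X_3$ we integrate from $z=0$, which gives a gauge vector of size $\Ord(z^3)$ and keeps $h$ in $X_3$. With $n$ the normal direction, and with traces and divergences of $q$ taken with $\gamma$, the frame components of $Lh$ are
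\begin{align}
(Lh)_{ab}&=-\vartheta(\vartheta-3)(q_{ab}-\gamma_{ab}\tr q)+\Ord(z^2q),\label{tan}\\
(Lh)_{na}&\propto z\,\vartheta(\dv q-d\tr q)_a+\Ord(z^3q),\qquad (Lh)_{nn}=-2\vartheta\tr q+\Ord(z^2q).\label{con}
\end{align}
The remainders include $\vartheta$-derivatives of $q$. In a fixed sector, (\ref{tan}) is a Fuchsian system with exponents $0$ and $3$ and coefficients even in $z$. Its homogeneous solutions are $q=q_0+z^2q_2+z^3q_3+\dots$, and they are determined by $q_0$ and $q_3$.

For $u\in\Ker$ we have $q_0=0$, and $T[u]:=q_3$ is transverse and traceless by (\ref{con}). It is a multiple of the leading coefficient of the linearized Weyl tensor, so it vanishes if $u$ is pure gauge. Conversely, if $T[u]=0$ then $q\equiv0$ near the boundary, so $u=\Lie_\xi\bar g$ everywhere. In that case $\xi$ agrees near the boundary with a Killing field, up to the FG gauge vector. All Killing fields are $2\pi$-periodic and are determined by their values on an open set. Hence
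\begin{equation}
\label{gauge}
\Lie_\xi\bar g\in\Ker\quad\Longrightarrow\quad \xi\ \text{is periodic and equals a Killing field plus }\Ord(z^3).
\end{equation}
In particular, pure gauge elements of $\Ker$ are orthogonal to every divergence-free $S\in X_4$.

\medskip
\noindent\textbf{Lemma.} \textit{Let $S\in X_4$ and $\dv S=0$. Then $Lh=S$ has a solution $h\in X_3$ if and only if $\langle v,S\rangle=0$ for all $v\in\Ker$.}
\medskip

This is a covariant form of the consistency conditions of \cite{R,ff}. Necessity follows from the symmetry of $L$. We prove sufficiency in a fixed (complexified) sector, in three steps.

\textit{Near the center.} Use the Gaussian gauge based on the totally geodesic hypersurface $x^3=0$. At fixed frequency the tangential equations form a Cauchy--Kovalevskaya system. By the Bianchi identity the constraints hold everywhere once they hold at $x^3=0$. On that hypersurface take a conformal perturbation of the induced metric, and take the conjugate momentum to be the trace-reversed symmetrized gradient of a vector. The constraints then become wave equations for a scalar and a vector, again solvable by the Cauchy--Kovalevskaya theorem. Projecting onto the sector gives an analytic solution near $r=0$.

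\textit{Near the boundary.} For any $q_3$ the tangential equations have a smooth solution $q=z^3q_3+\Ord(z^4)$. The error $Z=Lh-S$ is divergence-free and has no tangential components. Hence $\sqrt{-\bar g}\,Z^z{}_a$ is independent of $z$, and if it vanishes, so is $z\sqrt{-\bar g}\,Z_{nn}$. By (\ref{con}), $Z=0$ provided $q_3$ is trace-free and $\dv q_3$ is the appropriate multiple of the flux $\lim z^{-4}S_{na}$. This is a finite-dimensional linear problem. It is solvable if the flux is orthogonal to the conformal Killing fields of $\gamma$. These extend to Killing fields $\xi$ of AdS, and the orthogonality is the divergence theorem for $S^{\mu\nu}\xi_\nu$ over one period.

\textit{Matching.} After subtracting the two local solutions, multiplied by radial cutoffs, we may assume that $S$ vanishes near the center and near the boundary. Integrate the tangential equations in the FG gauge outwards, starting from zero. The constraints propagate as above, so $Lh=S$, and it remains to remove $q_0$.

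Call $q_0$ trivial if $q_0=\Lie_\eta\gamma+\phi\gamma$ with $\eta,\phi$ in the sector. A trivial $q_0$ is removed by a residual FG gauge transformation, cut off away from the boundary. The kernel of $(\eta,\phi)\mapsto q_0$ consists of the conformal Killing fields. There is at most one in each sector, and none for $\ell\geq2$. The numbers of components of $q_0$ and of $(\eta,\phi)$ are as follows:
\[
\begin{array}{c|ccccc}
 & \ell\geq2\text{ polar} & \ell\geq2\text{ axial} & \ell=1\text{ polar} & \ell=1\text{ axial} & \ell=0\\ \hline
q_0 & 4&2&3&1&2\\
(\eta,\phi)&3&1&3&1&2
\end{array}
\]
So modulo trivial terms, $q_0$ lies in a space which is one-dimensional in the three cases below and zero otherwise.

(i) $\ell\leq1$ and the sector contains a Killing field $\xi$. Then $\Lie_{t\xi}\bar g$ is a regular homogeneous solution in the same sector. Its $q_0$ is nontrivial by (\ref{gauge}), since $t\xi$ is not periodic. We subtract a multiple of it.

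(ii) $\ell\geq2$ and (\ref{spectrum}) fails. Then the regular homogeneous solution has nontrivial $q_0$, and we subtract a multiple of it.

(iii) $\ell\geq2$ and (\ref{spectrum}) holds. Let $v$ be the eigenmode in the conjugate sector. By (\ref{green}) and (\ref{tan}), $\langle v,S\rangle$ is a nonzero multiple of $\int_{z=0}T[v]\cdot q_0$. Since $T[v]$ is nonzero, transverse and traceless, this functional of $q_0$ is nonzero and annihilates the trivial terms. So $\langle v,S\rangle=0$ means that $q_0$ is trivial. This proves the lemma.

\subsection{The resonances.}

Modulo gauge, the complexification of $\Ker$ is $V\oplus\bar V$, where $V$ is spanned by the eigenmodes of positive frequency. The generators of $so(3,2)$ shift frequencies by at most one, so they preserve $V$ and $\bar V$. Polar modes have parity $(-1)^\ell$ and axial modes $(-1)^{\ell+1}$. By (\ref{spectrum}), the isometry
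\begin{equation}
I:(t,x)\mapsto(t+\pi,-x)
\end{equation}
therefore acts as $-1$ on $V\oplus\bar V$.

For $u\in\Ker$ the source $E_2(u,u)$ is divergence-free by (\ref{bianchi}). So the symmetric trilinear form $\langle v,E_2(u,u')\rangle$ on $\Ker$ is gauge invariant. It is also invariant under $I$, and hence it vanishes. By the lemma there is $h_2\in X_3$, which can be chosen quadratic in $u$, with $Lh_2=-E_2(u,u)$. Define
\begin{equation}
\label{W}
W(u)=\tfrac14\langle u,E_3(u,u,u)\rangle+\tfrac12\langle h_2,E_2(u,u)\rangle .
\end{equation}
This does not depend on the choice of $h_2$.

When $u$ varies in the direction $v\in\Ker$, we have $L\,\delta h_2=-2E_2(u,v)$. Hence $\langle\delta h_2,E_2(u,u)\rangle=-\langle L\,\delta h_2,h_2\rangle=2\langle h_2,E_2(u,v)\rangle$, and
\begin{equation}
\label{grad}
dW(u)[v]=\langle v,S_3\rangle,\qquad S_3=E_3(u,u,u)+2E_2(u,h_2).
\end{equation}
The tensor $S_3$ is the third order source. Thus its resonant part is the gradient of $W$. Since $S_3$ is divergence-free, $W$ is gauge invariant. It is also $so(3,2)$-invariant: for $v=\Lie_\xi u$ with $\xi$ Killing we may take $\delta h_2=\Lie_\xi h_2$, and the integrands in (\ref{W}) change by divergences with zero flux.

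Regard $W$ as a symmetric quadrilinear form on $V\oplus\bar V$. The $(+++)$ couplings are $W(a,b,c,\bar e)$ with $a,b,c,e\in V$. We claim that
\begin{equation}
\label{rule}
W(a,b,c,\bar e)=0 .
\end{equation}

Normalize the quadratic Casimir operator of $so(3,2)$ so that it equals $\omega(\omega-3)+\ell(\ell+1)$ on a spin $\ell$ multiplet of frequency $\omega$ annihilated by the lowering operators. Evaluate it on a symmetric tensor $h$ at a point. The transvections at that point contribute $\Box h$, and the Lorentz generators contribute $8h-2\bar g\tr h$. So the Casimir operator is $6-P$. By (\ref{L}), $Pu$ is pure gauge for $u\in\Ker$. Hence the Casimir operator equals $6$ on $\bar V$, and also on its dual.

By invariance of $W$, the functionals $W(a,b,c,\cdot)$ span a submodule of that dual. All frequencies in it are at least $3+3+3=9$. If the submodule were nonzero, a multiplet of lowest frequency would be annihilated by the lowering operators. The Casimir operator would be at least $54$ on it, which is impossible. This proves (\ref{rule}).

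\subsection{The frequency correction.}

Let $u\in\Ker$ be real, with a single frequency $\omega\geq3$. We look for a metric with components
\begin{equation}
\label{series}
g=\bar g+\left(\epsilon u+\epsilon^2h_2+\epsilon^3h_3+\epsilon^4h_4\right)(\Omega t,x),\qquad \Omega=1+\mu\epsilon^2 .
\end{equation}
This replaces $\partial_t$ by $\Omega\partial_t$ in (\ref{E}). Let $L'=dL/d\Omega$ at $\Omega=1$. It is symmetric, and it maps $X_3$ to $X_4$ because each $\partial_t$ comes with a factor $z$. The source at each order is thus in $X_4$. By (\ref{bianchi}) it is divergence-free once the lower order equations hold.

The third order equation is $Lh_3=-S_3-\mu L'u$. Put $Q(u)=-\frac12\langle u,L'u\rangle$, which is gauge invariant since $\dv L'u=0$. By the lemma and (\ref{grad}), $h_3$ exists if and only if
\begin{equation}
\label{crit}
dW(u)[v]=\mu\,dQ(u)[v]
\end{equation}
for all $v\in\Ker$. Only $v$ of frequency $\omega$ or $3\omega$ can contribute, and for $3\omega$ both sides vanish by (\ref{rule}). So (\ref{crit}) is a condition within the eigenspace of $\omega$.

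The fourth order imposes no further condition. By projection we can take $u$ and $h_3$ odd under $I$, and $h_2$ even. The fourth order source is then even, while every $v\in\Ker$ is odd up to gauge. So $h_4$ exists.

It remains to show that $Q>0$. This is the positivity of the linearized energy \cite{ad}, and we give a short derivation. Let $b_{ij}$ be the hyperbolic metric of a slice, $\mathcal D$ its connection, and $\kappa_{ij}=(\partial_tu_{ij}-2\mathcal D_{(i}u_{j)t})/(2\sqrt A)$ the linearized extrinsic curvature. The momentum constraint says that $\pi=\kappa-b\tr\kappa$ is divergence-free.

The quadratic Einstein--Hilbert action is $-\frac14\langle u,Lu\rangle$. In its Arnowitt--Deser--Misner form, time derivatives occur only in the term $B(\kappa,\kappa)$, where
\[
B(\kappa,\kappa')=\int(\kappa\cdot\kappa'-\tr\kappa\tr\kappa')\,\sqrt A\;d\mathrm{vol}_b\,dt .
\]
Differentiating in $\Omega$ and using the constraint gives $Q=4B(\kappa,\kappa)$.

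Solve $(\Delta_b-3)\chi=\tr\kappa$ with $\chi$ and its derivatives $\Ord(z^2)$. This is possible because $\Delta_b-3$ is an isomorphism for weights in $(-1,3)$ \cite{lee}. The tensor $\kappa^\chi=\mathcal{DD}\chi-\chi b$ has the same trace as $\kappa$ and also satisfies the constraint. Since $\mathcal{DD}\sqrt A=\sqrt A\,b$,
\begin{equation}
\label{sym}
\sqrt A\,\kappa^\chi_{ij}=\mathcal D_{(i}\big(\sqrt A\,\mathcal D_{j)}\chi-\chi\mathcal D_{j)}\sqrt A\big).
\end{equation}
Integration by parts gives $B(\kappa,\kappa^\chi)=B(\kappa^\chi,\kappa^\chi)=0$. Therefore
\[
Q=4\int|\kappa-\kappa^\chi|^2\sqrt A\;d\mathrm{vol}_b\,dt\geq0 .
\]
If $Q=0$ then $\kappa=\kappa^\chi$. By (\ref{sym}), $\partial_tu_{ij}$ is then a symmetrized gradient, and so is $u_{ij}$ because $\omega\neq0$. The data $(u_{ij},\kappa_{ij})$ on every slice are those of a deformation of the slice in AdS. The linearized Weyl tensor vanishes, and $u$ is pure gauge.

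So the admissible seeds are exactly the critical points of $W$ on the sphere $Q=1$ in the eigenspace, and $\mu=2W(u)$. Both $W$ and $Q$ are invariant under $O(2)\times O(3)$, where $O(2)$ consists of time translations and reflections. By symmetric criticality \cite{palais}, a critical point within the fixed subspace of a subgroup is a critical point in the whole eigenspace. Since $W$ is even, the Lusternik--Schnirelmann theorem applies. We have proved the following.

\medskip
\noindent\textbf{Theorem 2.} \textit{Let $d=3$.}

\textit{(a) Every finite superposition of eigenmodes has a regular, periodic, asymptotically AdS second order correction. The resonant terms at third order are the gradient of the quartic form (\ref{W}), and all $(+++)$ couplings vanish.}

\textit{(b) Let $\omega\geq3$ be an integer. Suppose that the real eigenmodes of frequency $\omega$ fixed by a subgroup of $O(2)\times O(3)$ form a space of dimension $k\geq1$. Then this space contains at least $k$ pairwise non-proportional seeds $u$ for which a metric (\ref{series}), with $h_2,h_3,h_4\in X_3$, solves the vacuum Einstein equations up to $\Ord(\epsilon^5)$.}

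\section{Application: counting the families.}

\paragraph{Modes of $AdS_5$ as the seed.}
For $d=4$, (\ref{mult}) gives $k=1$ for $\omega_0=6+2j$. These are the frequencies of the geons of \cite{im}. Theorem~1 shows that the fundamental branch and all overtones exist, and that their expansions in the gauge $\dv\widehat h=0$ have a positive radius of convergence.

\paragraph{Modes of $AdS_6$ as the seed.}
For $d=5$ and trivial $H$, every integer $\omega_0\geq7$ occurs, with $k=\lfloor(\omega_0-5)/2\rfloor$. The degeneracy has the same $\ell+2j$ pattern as in axially symmetric $AdS_4$. The first double frequency is $\omega_0=9$, with modes
\[
\varphi_{0,1}\propto A^{-9/2}(9-7r^2),\qquad \varphi_{2,0}\propto A^{-9/2}(\varrho^2-8y^2).
\]
Two exact families come from the maximum and the minimum of $W_\epsilon$ on $\RR P^1$. The reflection $y\mapsto-y$ acts on each eigenspace as $(-1)^N$, so it does not identify different families.

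\paragraph{Axially symmetric and helical modes of $AdS_4$ as the seed.}
The polar seeds of \cite{R} are those fixed by rotations about an axis, by time reversal, and by a reflection in a plane containing the axis. For axial seeds this reflection is combined with a shift by half a period. Theorem~2 gives at least $\lfloor(\omega-1)/2\rfloor$ polar and $\lfloor(\omega-2)/2\rfloor$ axial families for every $\omega$. These are the numbers found in \cite{R} for $\omega\leq8$.

Helical seeds with azimuthal number $1\leq m<\omega$ are those fixed by $(t,\phi)\mapsto(t+ms,\phi+\omega s)$ and by $(t,\phi)\mapsto(-t,-\phi)$. There is one mode for each $\ell$ with $\max(m,2)\leq\ell\leq\omega-1$, so there are at least $\omega-\max(m,2)$ families. For $(\omega,m)=(5,2)$ this is the number constructed in \cite{mfgf}.

\paragraph{A check on the gradient structure.}
Take the two cubic equations given in \cite{R} for polar modes with $\omega=5$. In terms of the amplitudes $a=\eta$ and $b=1-\eta$ of the two modes, their left-hand sides are
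\begin{align*}
p_1&=-314801344\,a^3+23456160\,a^2b-291228450\,ab^2+22494375\,b^3,\\
p_2&=141779456\,a^3-5280942560\,a^2b+1223694000\,ab^2-10200766875\,b^3 .
\end{align*}
Equation (\ref{grad}) predicts that $\partial_bp_1$ and $\partial_ap_2$ are proportional. Indeed, all three coefficients satisfy $272\,\partial_bp_1=15\,\partial_ap_2$.

\paragraph{Remarks on equality.}
The coincidence observed in \cite{R} means that $W$ has the smallest number of critical points that the topology of $\RR P^{k-1}$ allows. If all critical points are nondegenerate, their number has the parity of the Euler characteristic, which is that of $k$. Any additional families must then come in pairs.

\section{Conclusions.}

Vacuum TP solutions exist arbitrarily close to AdS in every spacetime dimension from five upwards. In the symmetry class used here, the multiplicity of an eigenfrequency bounds the number of families from below. In $3+1$ dimensions the $(+++)$ resonances vanish because of the AdS isometries, and the same bound holds through fourth order for every eigenfrequency.

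Two questions from \cite{R} remain open. The first is whether the number of families can exceed the multiplicity in the sectors considered there; this requires quantitative information about $W$. The second is exact existence in $3+1$ dimensions. At fifth order the higher harmonics impose conditions that (\ref{rule}) does not remove, and a convergence proof would also have to control small divisors.

\begin{thebibliography}{99}

\bibitem{br} P. Bizo\'n, A. Rostworowski, Phys. Rev. Lett. \textbf{107}, 031102 (2011), arXiv:1104.3702.

\bibitem{mr} M. Maliborski, A. Rostworowski, Phys. Rev. Lett. \textbf{111}, 051102 (2013), arXiv:1303.3186.

\bibitem{dhs} O.J.C. Dias, G.T. Horowitz, J.E. Santos, \textit{Gravitational turbulent instability of anti-de Sitter space}, Class. Quantum Grav. \textbf{29}, 194002 (2012), arXiv:1109.1825.

\bibitem{hs} G.T. Horowitz, J.E. Santos, \textit{Geons and the instability of anti-de Sitter spacetime}, arXiv:1408.5906.

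\bibitem{R} A. Rostworowski, \textit{Higher order perturbations of Anti-de Sitter space and time-periodic solutions of vacuum Einstein equations}, arXiv:1701.07804; see also arXiv:1612.00042.

\bibitem{mfgf} G. Martinon, G. Fodor, P. Grandcl\'ement, P. Forg\'acs, \textit{Gravitational geons in asymptotically anti-de Sitter spacetimes}, arXiv:1701.09100.

\bibitem{ds} O.J.C. Dias, J.E. Santos, \textit{AdS nonlinear instability: breaking spherical and axial symmetries}, arXiv:1705.03065.

\bibitem{ff} G. Fodor, P. Forg\'acs, \textit{Anti-de Sitter geon families}, arXiv:1708.09228.

\bibitem{im} T. Ishii, K. Murata, \textit{Black resonators and geons in $AdS_5$}, arXiv:1810.11089.

\bibitem{cs1} A. Chatzikaleas, J. Smulevici, \textit{Nonlinear periodic waves on the Einstein cylinder}, Anal. PDE \textbf{17} (2024).

\bibitem{cdk} P.T. Chru\'sciel, E. Delay, P. Klinger, \textit{Non-singular spacetimes with a negative cosmological constant: V. Boson stars}, arXiv:1708.02878.

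\bibitem{cs2} A. Chatzikaleas, J. Smulevici, \textit{On the Fourier analysis of the Einstein-Klein-Gordon system: Limiting behaviour of the Fourier coefficients}, arXiv:2611.30759.

\bibitem{ch} P.T. Chru\'sciel, \textit{On periodic solutions of nonlinear wave equations, including Einstein equations with a negative cosmological constant}, arXiv:1711.11261.

\bibitem{gl} C.R. Graham, J.M. Lee, \textit{Einstein metrics with prescribed conformal infinity on the ball}, Adv. Math. \textbf{87}, 186 (1991).

\bibitem{lee} J.M. Lee, \textit{Fredholm operators and Einstein metrics on conformally compact manifolds}, Mem. Amer. Math. Soc. \textbf{183} (2006), arXiv:math/0105046.

\bibitem{acd} M.T. Anderson, P.T. Chru\'sciel, E. Delay, arXiv:gr-qc/0401081; P.T. Chru\'sciel, E. Delay, \textit{Non-singular, vacuum, stationary space-times with a negative cosmological constant}, arXiv:gr-qc/0512110.

\bibitem{bohme} R. B\"ohme, \textit{Die L\"osung der Verzweigungsgleichungen f\"ur nichtlineare Eigenwertprobleme}, Math. Z. \textbf{127}, 105 (1972).

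\bibitem{weinstein} A. Weinstein, \textit{Normal modes for nonlinear Hamiltonian systems}, Invent. Math. \textbf{20}, 47 (1973).

\bibitem{yang} I-S. Yang, \textit{The missing top of AdS resonance structure}, arXiv:1501.00998.

\bibitem{en} O. Evnin, R. Nivesen, \textit{AdS perturbations, isometries, selection rules and the Higgs oscillator}, JHEP \textbf{01} (2016) 151, arXiv:1512.00349.

\bibitem{vdd} L. van den Dries, Bull. Amer. Math. Soc. \textbf{15}, 189 (1986); L. van den Dries, C. Miller, \textit{Geometric categories and o-minimal structures}, Duke Math. J. \textbf{84}, 497 (1996).

\bibitem{iw} A. Ishibashi, R.M. Wald, \textit{Dynamics in non-globally-hyperbolic static spacetimes III: anti-de Sitter spacetime}, Class. Quantum Grav. \textbf{21}, 2981 (2004).

\bibitem{ad} L.F. Abbott, S. Deser, \textit{Stability of gravity with a cosmological constant}, Nucl. Phys. B \textbf{195}, 76 (1982).

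\bibitem{palais} R.S. Palais, \textit{The principle of symmetric criticality}, Commun. Math. Phys. \textbf{69}, 19 (1979).

\end{thebibliography}
\end{document}
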